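\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Abn}{Abn}
\DeclareMathOperator{\re}{Re}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\title[The Sard conjecture fails for Carnot groups]{The Sard conjecture fails for Carnot groups and for polynomial distributions of corank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a Carnot group of step three in which any two points are joined by a singular horizontal curve. Its endpoint map has no regular values. This disproves the sub-Riemannian Sard conjecture for Carnot groups, in the lowest possible step, and hence for real-analytic distributions. We also give an explicit polynomial bracket-generating distribution of corank one on $\R^7$ with the same property. This disproves the corank-one and the minimal rank Sard conjectures.
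\end{abstract}

\maketitle

\section{Introduction}

Let $\Delta$ be a bracket-generating distribution on a connected manifold $M$. The endpoint map at $x\in M$ sends a horizontal $W^{1,2}$ curve $\gamma:[0,1]\to M$ with $\gamma(0)=x$ to $\gamma(1)$. Its critical points are the \emph{singular}, or abnormal, curves. Its set of critical values is denoted by $\Abn(x)$. The Sard conjecture of Zhitomirskii and Montgomery \cite[\S10.2]{Mo} asserts that $\Abn(x)$ has measure zero. Agrachev \cite[Problem III]{Ag} asked whether $\Abn(x)$ can be all of $M$.

\subsection*{Previous results}
In the $C^\infty$ category the conjecture was recently disproved by Lerario, Rizzi and Tiberio \cite{LRT2}, who found a rank-two distribution on $\R^4$ with $\Abn(0)=\R^4$. Wang and Zelenko \cite{WZ} then gave an equiregular rank-two example in dimension nine. Both constructions build infinitely many accumulating bumps into the coefficients, so neither is analytic. The real-analytic case, and in particular that of Carnot groups, is explicitly left open in \cite{LRT2}. Both examples also have corank at least two.

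For Carnot groups the known results are positive. The conjecture holds in step two \cite{AGL,LMOPV}, in rank two and step four, in rank three and step three \cite{BV}, for filiform groups \cite{BNV}, and for metabelian groups of rank two \cite{LLNPR}. In every Carnot group it holds for the restriction of the endpoint map to suitable spaces of piecewise analytic controls \cite{LRT1}.

The known results in corank one are also positive. A strong form of the conjecture holds for analytic distributions in dimension three \cite{BFPR}. Belotto da Silva, Parusi\'nski and Rifford \cite[Theorem 1.3]{BPR1} proved the conjecture in corank one when their abnormal foliation has constant rank $0$ or $1$ outside a singular set of measure zero. This covers dimension four and generic distributions. The \emph{minimal rank Sard conjecture} concerns only the curves at which the rank of the endpoint map equals the rank of $\Delta$. In corank one it is equivalent to the Sard conjecture. The same authors proved it for analytic distributions whose abnormal foliation is ``splittable'', and left open whether that hypothesis always holds \cite[Theorem 1.1 and \S2.1]{BPR2}.

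\subsection*{New results}

\begin{main}\label{A}
There is a Carnot group $G$ of step $3$ in which any two points $g,g'$ are joined by a singular horizontal curve. Thus $\Abn(g)=G$ for every $g$, and the endpoint map has no regular values.

The curve can be chosen with a $C^\infty$ control and with length at most $C\,d(g,g')$, where $d$ is the Carnot--Carath\'eodory distance and $C$ does not depend on $g,g'$.
\end{main}

The step is optimal by \cite{AGL,LMOPV}. A curve in a product $G\times G'$ is singular as soon as its projection to $G$ is singular. Hence there are Carnot groups with no regular values in every step $s\ge3$.

\begin{main}\label{B}
On $\C^3$, with coordinates $(r,x,y)$, put $D=rx(x^2-r^2)$ and $\lambda=\frac14+\frac{i\log2}{2\pi}$, and consider the polynomial $1$-form
\begin{equation}\label{alphaB}
\alpha=\frac{D^4}{r^2}\left[r\,dy-y\,dr+\Big(\frac{\lambda y}{x}+\frac{r}{x-r}+\frac{rD^4}{x+r}\Big)(r\,dx-x\,dr)\right].
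\end{equation}
The corank-one distribution $\Delta=\ker(dz-\re\alpha)$ on $\C^3\times\R_z=\R^7$ is bracket-generating, and any two points of $\R^7$ are joined by a singular horizontal curve.
\end{main}

So the corank-one Sard conjecture and the minimal rank Sard conjecture are false, even for polynomial distributions. The abnormal foliation of this example has rank $2$ outside a proper algebraic set. Therefore the rank hypothesis of \cite[Theorem 1.3]{BPR1} is sharp. Also, splittability is not automatic and cannot be removed from \cite[Theorem 1.1]{BPR2}.

We make no attempt to minimize the size of $G$; our construction has rank $38^{112}$. We do not settle the \emph{minimizing} Sard conjecture, which is true in Carnot groups of step three \cite{LMOPV}. Corank one in dimensions five and six is not settled here either.

\subsection*{The idea}
Kupka's counterexample to Sard's theorem in infinite dimensions \cite{Ku}, on which \cite{LRT2,WZ} are based, uses one bump for each digit of a real number. We produce the digits dynamically, by iterating finitely many moves. The moves act on a plane with coordinates $(r,y)$. They translate the slope $\theta=y/r$, or they expand $\theta$ and contract $r$. Alternating them keeps $\theta$ bounded while $r\to0$ geometrically. Each move has length $O(r)$, so \emph{every} initial point reaches the origin in finite length, although the moves preserve an area form. This is an algebraic relative of the Hirsch foliation, which is used in \cite[\S2.2]{BPR2}, on an abstract manifold with a smooth metric, to illustrate non-splittability.

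In Section \ref{sec:loops} this mechanism gives singular loops with two prescribed cubic integrals. In a Carnot group all the other coordinates must be prescribed as well. Section \ref{sec:group} achieves this by arranging many copies of the construction on a grid, so that the remaining conditions form an underdetermined homogeneous linear system. Section \ref{sec:corank} proves Theorem \ref{B} and is independent of Sections \ref{sec:loops} and \ref{sec:group}.

\section{Characteristic paths}

An \emph{arc} is a smooth map $[0,1]\to\R^m$. A \emph{tail} is an infinite concatenation of arcs $\gamma_1,\gamma_2,\dots$, completed by its limit point $0$, such that for some $q<1$ we have $\|\gamma_n\|_{C^k}\le C_kq^n$ for all $n,k$. A \emph{path} is a finite concatenation of arcs, tails and reversed tails. In Sections \ref{sec:loops} and \ref{sec:group}, a \emph{loop} is a path from $0$ to $0$.

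Every path has finite length and admits a $C^\infty$ parametrization on $[0,1]$. Indeed, run each arc with a fixed smooth time change that is flat at both ends, and give the $n$th arc of a tail a time interval of length proportional to $n^{-2}$. On that interval the $k$th derivative is $O(n^{2k}q^n)$, which tends to $0$.

Given a $1$-form $\beta$ on $\R^m$, a path $\gamma$ is \emph{$\beta$-characteristic} if
\[
d\beta_{\gamma(t)}(\dot\gamma(t),\cdot)=0\quad\text{for almost every }t.
\]
This property is preserved by reparametrization, reversal and concatenation.

Smooth $1$-forms $\beta^1,\dots,\beta^k$ on $\R^m$ define a distribution on $\R^m\times\R^k$ by the equations $dz_j=\beta^j$. It is spanned by the fields $X_e=e+\sum_j\beta^j(e)\,\partial_{z_j}$, for $e\in\R^m$. We have
\begin{equation}\label{brackets}
[X_e,X_{e'}]=\sum_jd\beta^j(e,e')\,\partial_{z_j},\qquad [X_e,f\partial_{z_j}]=(\partial_ef)\,\partial_{z_j}\quad\text{for }f\in C^\infty(\R^m).
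\end{equation}
Along a horizontal lift of a path $\gamma$, the coordinate $z_j$ increases by $\int_\gamma\beta^j$. The following criterion is standard; compare \cite[Lemma 2.1]{LRT2}.

\begin{lemma}\label{singular}
If $\gamma$ is characteristic for $\beta=\sum t_j\beta^j$, where $t\in\R^k\setminus\{0\}$, then its horizontal lifts are singular.
\end{lemma}

\begin{proof}
For a $W^{1,2}$ variation $\xi$ with $\xi(0)=0$, integration by parts gives
\[
\frac{d}{d\varepsilon}\Big|_{\varepsilon=0}\int_{\gamma+\varepsilon\xi}\beta
=\beta_{\gamma(1)}(\xi(1))+\int_0^1d\beta_\gamma(\xi,\dot\gamma)=\beta_{\gamma(1)}(\xi(1)).
\]
So the nonzero covector $\sum t_j\,dz_j-\beta_{\gamma(1)}$ annihilates the image of the differential of the endpoint map.
\end{proof}

A \emph{cubic form} is a linear combination of the $1$-forms $x_ix_j\,dx_k$. It is \emph{square-free} if only terms with $i,j,k$ distinct occur. Let $\varphi$ be a cubic form and $\gamma$ a $\varphi$-characteristic path. For every real $\varepsilon$, the path $\varepsilon\gamma$ is again $\varphi$-characteristic, and this scaling multiplies integrals of cubic forms by $\varepsilon^3$. Cartan's formula for the Euler field $E=\sum x_i\partial_i$ reads $3\varphi=d\varphi(E,\cdot)+d(\varphi(E))$. Hence
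\begin{equation}\label{euler}
\int_\gamma\varphi=0\quad\text{for every $\varphi$-characteristic loop }\gamma.
\end{equation}

\section{Characteristic loops with prescribed integrals}\label{sec:loops}

\begin{proposition}\label{gadget}
There are square-free cubic forms $\varphi_1,\varphi_2$ on $\R^{38}$ and a constant $C$ with the following property. For every $z\in\R^2$ there are a nontrivial linear combination $\psi$ of $\varphi_1,\varphi_2$ and a $\psi$-characteristic loop $\gamma$, of length at most $C|z|^{1/3}$, such that
\[
\int_\gamma\varphi_1=z_1,\qquad\int_\gamma\varphi_2=z_2.
\]
\end{proposition}

The proof occupies the rest of this section.

\subsection{Imposing linear constraints}
On $\R^7$, with coordinates $(r,\bar r,y,s,u,v,w)$, put
\[
\eta=r\bar r\,dy+sy\,du+sr\,dv,\qquad \eta'=sr\,dw,\qquad \eta_\tau=\eta+\tau\eta'\quad(|\tau|\le1).
\]
Consider the six independent linear functions
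\[
\ell_1=\bar r-r,\quad\ell_2=u,\quad\ell_3=v,\quad\ell_4=w,\quad\ell_5=s-r,\quad\ell_6=s-u-v-w.
\]
On $\R^{19}=\R^7\times\R^6_p\times\R^6_q$ define
\[
\widehat\eta=\eta+\sum_{j=1}^6\ell_jp_j\,dq_j,\qquad \widehat\eta_\tau=\widehat\eta+\tau\eta'.
\]
Both $\widehat\eta$ and $\eta'$ are square-free cubic forms. The new variables act as Lagrange multipliers that can be switched on and off.

\begin{lemma}\label{absorb}
Let $J\subset\{1,\dots,6\}$ and $U=\bigcap_{j\in J}\ker\ell_j\subset\R^7$. Let $\gamma$ be an arc in $U$ that is characteristic for the restriction of $\eta_\tau$ to $U$. Then there is an $\widehat\eta_\tau$-characteristic path in $\R^{19}$ from $(\gamma(0),0,0)$ to $(\gamma(1),0,0)$ whose projection to $\R^7$ is $\gamma$, up to pauses.
\end{lemma}

\begin{proof}
The covector $d\eta_\tau(\dot\gamma,\cdot)$ vanishes on $U$, so it equals $\sum_{j\in J}f_j(t)\,d\ell_j$ for unique smooth functions $f_j$. Consider a path $(x,p,q)$ with $x\in U$ and with $p_j=q_j=0$ for $j\notin J$. Along it every product $\ell_jp_j$ vanishes. The contraction of $d\widehat\eta_\tau$ with its velocity is therefore
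\[
d\eta_\tau(\dot x,\cdot)-\sum_{j\in J}p_j\dot q_j\,d\ell_j .
\]
Fix $R>0$. This expression vanishes on each of the following four arcs.
\begin{enumerate}
\item With $x=\gamma(0)$ and $q=0$, raise the $p_j$, $j\in J$, linearly from $0$ to $R$.
\item With $p$ fixed, follow $x=\gamma(t)$ and solve $\dot q_j=f_j/R$ for $j\in J$.
\item With $x=\gamma(1)$ and $q$ fixed, return $p$ linearly to $0$.
\item With $x=\gamma(1)$ and $p=0$, return $q$ linearly to $0$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Three moves}
For $R>0$ and $\theta\in\R$, let $[R,\theta]\in\R^{19}$ be the point with $r=\bar r=R$, with $y=Y:=R\theta$, and with all other coordinates zero.

Choose one of the coordinates $u,v,w$ and call it $c$. Set the other two equal to zero, and set $\bar r=r$. In the remaining coordinates $(r,y,s,c)$ of $\R^7$, the form $\eta_\tau$ restricts to
\[
r^2dy+sy\,dc\quad\text{if }c=u,\qquad\qquad r^2dy+\kappa sr\,dc\quad\text{if }c=v\text{ or }w,
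\]
where $\kappa=1$ for $c=v$ and $\kappa=\tau$ for $c=w$.

Starting at $(r,y,s,c)=(R,Y,0,0)$, we follow three arcs, lying successively in the hyperplanes $c=0$, $s=r$ and $s=c$. Each of these three-dimensional spaces is a subspace $U$ as in Lemma \ref{absorb}. On each of them $d\eta_\tau$ has the form $dF_1\wedge dF_2$ shown in the table, as direct differentiation confirms.
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|c|c|c|c}
c&\text{arc}&U&d\eta_\tau|_U=dF_1\wedge dF_2&\text{endpoint }(r,y,s,c)\\ \hline
u,v,w&1&c=0&d(r^2)\wedge dy&(R,\,Y,\,R,\,0)\\ \hline
v,w&2&s=r&d(r^2)\wedge d(y+\kappa c)&(R,\,Y-\kappa R,\,R,\,R)\\
v,w&3&s=c&dr\wedge d(2ry+\frac12\kappa s^2)&(R,\,Y-\frac34\kappa R,\,0,\,0)\\ \hline
u&2&s=r&d(ry)\wedge d(c-2r)&(2R,\,\frac12Y,\,2R,\,2R)\\
u&3&s=c&d(r^2-\frac12s^2)\wedge dy&(\sqrt2R,\,\frac12Y,\,0,\,0)
\end{array}
\]
On arc 1 we move $s$ linearly, and on arcs 2 and 3 we move $c$ linearly, to the value in the last column. The other coordinates are determined by keeping $F_1,F_2$ constant and $r>0$. For instance, the last two rows give $r=R+c/2$, $y=RY/r$, and $r=(2R^2+c^2/2)^{1/2}$, $y=Y/2$, respectively. Since $F_1$ and $F_2$ are constant on it, each arc is characteristic for $\eta_\tau|_U$.

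Apply the construction of Lemma \ref{absorb}, with the present value of $R$, to the three arcs. We obtain three $\widehat\eta_\tau$-characteristic paths in $\R^{19}$:
\begin{align*}
\text{the $u$-move:}\quad&[R,\theta]\longrightarrow[\sqrt2R,\ \theta/(2\sqrt2)],\\
\text{the $v$-move:}\quad&[R,\theta]\longrightarrow[R,\ \theta-\tfrac34],\\
\text{the $w$-move:}\quad&[R,\theta]\longrightarrow[R,\ \theta-\tfrac34\tau].
\end{align*}
Each move consists of twelve arcs of the form $t\mapsto R\,\Gamma(t,\theta,\tau)$, with $\Gamma$ smooth. This also holds for the $q$-coordinates, because the $f_j$ are homogeneous of degree two in $R$. For bounded $\theta$, the $C^k$ norms of these arcs are therefore at most $C_kR$.

The integral of $\eta'=sr\,dw$ over a $u$-move or a $v$-move is zero. Over a $w$-move it is
\begin{equation}\label{wmove}
\int_0^RR^2\,dw+\int_R^0Rw\,dw=\tfrac12R^3.
\end{equation}

\subsection{Descent to the origin}

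\begin{lemma}\label{descent}
For $|\theta|\le1$ and $|\tau|\le 1$ there is an $\widehat\eta_\tau$-characteristic path from $[1,\theta]$ to $0$, of uniformly bounded length, over which $\eta'$ has integral zero.
\end{lemma}

\begin{proof}
Suppose we are at $[R,\theta]$ with $|\theta|\le1$. A reversed $u$-move leads to $[R/\sqrt2,2\sqrt2\,\theta]$. At most three $v$-moves or reversed $v$-moves then lead to a point $[R/\sqrt2,\theta']$ with $|\theta'|\le1$. Repeat this indefinitely, starting with $R=1$. The $n$th round consists of a bounded number of arcs, with $C^k$ norms at most $C_k2^{-n/2}$. These arcs form the required tail.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gadget}]
Let $|\tau|\le1$. Go from $0$ to $[1,0]$ by reversing a path from Lemma \ref{descent}. Make the $w$-move to $[1,-\frac34\tau]$, and return to $0$ by Lemma \ref{descent}. This is an $\widehat\eta_\tau$-characteristic loop $\gamma_\tau$ of uniformly bounded length. By \eqref{wmove} and \eqref{euler},
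\[
\int_{\gamma_\tau}\eta'=\frac12,\qquad\int_{\gamma_\tau}\widehat\eta=-\frac\tau2.
\]
On $\R^{38}=\R^{19}\times\R^{19}$ put
\[
\varphi_1=\mathrm{pr}_1^*\widehat\eta+\mathrm{pr}_2^*\eta',\qquad\varphi_2=\mathrm{pr}_1^*\eta'+\mathrm{pr}_2^*\widehat\eta.
\]
For $z=0$ take the constant loop and $\psi=\varphi_1$. If $z\ne0$ and $|z_1|\le|z_2|$, take
\[
\tau=-z_1/z_2,\qquad\psi=\varphi_1+\tau\varphi_2,\qquad\gamma=\big((2z_2)^{1/3}\gamma_\tau,\ 0\big),
\]
using the real cube root. If $|z_1|>|z_2|$, exchange the indices $1,2$ and the two factors.
\end{proof}

\section{Proof of Theorem \ref{A}}\label{sec:group}

Put $b=38$, and let $e_1,\dots,e_b$ be the standard basis of $\R^b$. For a cubic form $\varphi$, write $B_\varphi(x,x')=d\varphi_x(x',\cdot)$. This covector is bilinear in $(x,x')$. If $\varphi$ is square-free, then $d\varphi$ is a combination of terms $x_i\,dx_j\wedge dx_k$ with distinct indices. We will use three properties of square-free forms:
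\begin{enumerate}
\item[(S1)] $\varphi$ restricts to zero on every coordinate $2$-plane;
\item[(S2)] $B_\varphi(e_i,e_i)=0$, so every path in a coordinate axis is $\varphi$-characteristic;
\item[(S3)] $B_\varphi(e_i,e_j)$ is a combination of the $dx_h$ with $h\notin\{i,j\}$.
\end{enumerate}

\subsection{The group}
Let $N=b^3$, and let $Q=\{1,\dots,N\}^b$. For $P\in Q$, let $L_i(P)$ be the \emph{line} through $P$ in direction $i$, that is, the set of points of $Q$ that agree with $P$ outside the $i$th coordinate. There are $m=bN^{b-1}$ lines. Let $V=\R^m$ have one basis vector $e_L$ and one coordinate $x_L$ for each line $L$. Define linear maps
\[
\pi_P:V\to\R^b,\quad\pi_P(x)=(x_{L_1(P)},\dots,x_{L_b(P)}),\qquad\quad\iota_P:\R^b\to V,\quad\iota_P(e_i)=e_{L_i(P)}.
\]
Two distinct points lie on at most one common line. Hence
\begin{equation}\label{axis}
\pi_P\iota_P=\mathrm{id},\qquad\pi_{P'}\iota_P(\R^b)\text{ is contained in a coordinate axis if }P'\ne P.
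\end{equation}
Put $\varphi_{P,k}=\pi_P^*\varphi_k$ for $P\in Q$ and $k=1,2$. By \eqref{axis} and (S1), for every loop $\gamma$ in $\R^b$,
\begin{equation}\label{orth}
\int_{\iota_P\gamma}\varphi_{P',k}=\delta_{PP'}\int_\gamma\varphi_k.
\end{equation}
By Proposition \ref{gadget}, it follows that no nontrivial combination of the $\varphi_{P,k}$ is exact. So the forms $d\varphi_{P,k}$ are linearly independent.

Let $G=V\times\Lambda^2V\times(\R^2)^Q$, with coordinates $(x,A,Z)$, and let $\Delta$ be the distribution
\[
dA=\tfrac12\,x\wedge dx,\qquad dZ_{P,k}=\varphi_{P,k}.
\]
It is spanned by the fields $X_L:=X_{e_L}$.

We check that $(G,\Delta)$ is a Carnot group of step $3$. By \eqref{brackets}, the field $[X_L,X_{L'}]$ has zero $x$-component, constant $A$-component $e_L\wedge e_{L'}$, and a $Z$-component that is linear in $x$. Brackets of length three are constant fields in the $Z$-directions, and are central. They span all the $Z$-directions. Indeed, a covector annihilating them gives a combination of the $d\varphi_{P,k}$ whose linear coefficients have zero derivatives, and such a combination is trivial.

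Thus the $X_L$, the $[X_L,X_{L'}]$ (one for each pair of lines) and the $\partial_{Z_{P,k}}$ form a global frame. They span a stratified Lie algebra of step $3$. Its elements are complete, because their flow equations are triangular. They therefore integrate to a transitive, locally free action of the corresponding Carnot group. Since $G$ is simply connected, the orbit map through $0$ is a diffeomorphism. It identifies $G$ with that group and the $X_L$ with a left-invariant basis of the first layer. We declare this basis orthonormal; all left-invariant metrics on $\Delta$ are equivalent.

\subsection{A path to a given point}
Fix $(\bar x,\bar A,\bar Z)\in G$. We construct a path in $V$ whose lift from $0$ ends at this point. It consists of finitely many loops based at $0$, followed by the segment $\sigma$ from $0$ to $\bar x$. The increments of $A$ and $Z$ over these pieces add up. We call the increment of $A$ the \emph{area}. The segment $\sigma$ has zero area.

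\emph{The third layer.} For each $P\in Q$, apply Proposition \ref{gadget} to
\[
z=\Big(\bar Z_{P,k}-\int_\sigma\varphi_{P,k}\Big)_{k=1,2}.
\]
We obtain a form $\psi_P$ and a loop $\gamma_P$. By \eqref{orth}, the loops $\iota_P\gamma_P$ and the segment $\sigma$ together produce the increment $\bar Z$.

\emph{The second layer.} Let $T\in\Lambda^2V$ be $\bar A$ minus the total area of the loops $\iota_P\gamma_P$. Write $T_{L,L'}=-T_{L',L}$ for its coefficient on $e_L\wedge e_{L'}$. We realize $T$ by parallelograms, using the fact that the loop $0\to\xi\to\xi+\xi'\to\xi'\to0$ has area $\xi\wedge\xi'$.

For $i<j$, an \emph{$(i,j)$-slice} is a subset $S\subset Q$ obtained by fixing the $i$th and $j$th coordinates. For each slice put
\[
\xi_S=\sum_{P\in S}e_{L_i(P)},\qquad\xi'_S=\sum_{P\in S}T_{L_i(P),L_j(P)}\,e_{L_j(P)}.
\]
Distinct points of $S$ differ in a coordinate other than $i$ and $j$. Therefore
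\begin{equation}\label{skew}
L_i(P)\cap L_j(P')=\emptyset\quad\text{for distinct }P,P'\in S.
\end{equation}
Each pair of distinct intersecting lines is $\{L_i(P),L_j(P)\}$ for exactly one $P$ and one pair $i<j$. It follows that
\[
T-\sum_S\xi_S\wedge\xi'_S,
\]
where the sum is over all slices, is a linear combination of bivectors $e_L\wedge e_{L'}$ with $L\cap L'=\emptyset$. So $T$ is the total area of finitely many parallelograms of two kinds:
\begin{enumerate}
\item[(a)] the parallelogram spanned by $\xi_S,\xi'_S$, one for each slice $S$;
\item[(b)] parallelograms in planes $\operatorname{span}(e_L,e_{L'})$ with $L\cap L'=\emptyset$.
\end{enumerate}
Each $\pi_P$ maps each of these into a coordinate $2$-plane. By (S1), they do not change $Z$.

Let $\gamma$ be the concatenation of the loops $\iota_P\gamma_P$, the parallelograms, and $\sigma$. Its horizontal lift joins $0$ to $(\bar x,\bar A,\bar Z)$.

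\subsection{The lift is singular}
For $t\in\R^Q$ put $\beta_t=\sum_Pt_P\,\pi_P^*\psi_P$. If $t\ne0$, this is a nontrivial combination of the $\varphi_{P,k}$. By Lemma \ref{singular}, it suffices to find $t\ne0$ for which $\gamma$ is $\beta_t$-characteristic. We have
\[
B_t(x,x'):=B_{\beta_t}(x,x')=\sum_Pt_P\,\pi_P^*B_{\psi_P}(\pi_Px,\pi_Px').
\]
In particular, a path is $\beta_t$-characteristic for every $t$ if, for each $P$, its image under $\pi_P$ is $\psi_P$-characteristic.

This applies to the loops $\iota_P\gamma_P$, by \eqref{axis} and (S2). It also applies to the parallelograms of kind (b): no point $P$ lies on both $L$ and $L'$, so each $\pi_P$ maps such a parallelogram into a coordinate axis. These pieces impose no condition on $t$.

Now consider the parallelogram of an $(i,j)$-slice $S$. For every $P$ we have $\pi_P\xi_S\in\R e_i$ and $\pi_P\xi'_S\in\R e_j$. By (S2), $B_t(\xi_S,\xi_S)=B_t(\xi'_S,\xi'_S)=0$. By bilinearity, the parallelogram is $\beta_t$-characteristic provided that
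\begin{equation}\label{eq1}
B_t(\xi_S,\xi'_S)=0,\qquad B_t(\xi'_S,\xi_S)=0.
\end{equation}
If $\pi_P\xi_S$ and $\pi_P\xi'_S$ are both nonzero, then $P\in L_i(P')\cap L_j(P'')$ for some $P',P''\in S$. By \eqref{skew}, $P'=P''=P$. So only points $P\in S$ contribute to \eqref{eq1}. By (S3), both covectors in \eqref{eq1} are then combinations of the $dx_L$ with $L\subset S$. There are $(b-2)N^{b-3}$ such lines. Hence \eqref{eq1} amounts to at most $2(b-2)N^{b-3}$ homogeneous linear equations in $t$. The number of slices is $\binom b2N^2$.

Finally, the segment $\sigma$ is $\beta_t$-characteristic provided that
\begin{equation}\label{eq2}
B_t(\bar x,\bar x)=0.
\end{equation}
This gives $m=bN^{b-1}$ more homogeneous linear equations.

The total number of equations in \eqref{eq1} and \eqref{eq2} is at most
\[
\big(b(b-1)(b-2)+b\big)N^{b-1}<b^3N^{b-1}=N^b.
\]
There are $N^b$ unknowns $t_P$, so a nonzero solution exists. The lift of $\gamma$ is therefore singular.

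Like every path, $\gamma$ has a $C^\infty$ parametrization. By construction and Proposition \ref{gadget}, its length is bounded when the target ranges over a bounded subset of $G$, for instance over the unit sphere of $d$. Dilations and left translations preserve singular curves and multiply lengths and distances by the same factor. Applying them gives the statement for all pairs $g,g'$. \qed

\section{Proof of Theorem \ref{B}}\label{sec:corank}

In this section $r,x,y,w,\theta$ are complex. Since $D^2=r^2x^2(x-r)^2(x+r)^2$, the form \eqref{alphaB} is $D^2$ times a polynomial $1$-form. Thus $\alpha$ is polynomial, and $d\alpha$ vanishes at every point of the cone $\{D=0\}$.

On $\{D\ne0\}$ put
\[
w=x/r\in\C\setminus\{0,\pm1\},\qquad\theta=y/r,\qquad\rho=D^4=r^{16}w^4(w^2-1)^4.
\]
These are local holomorphic coordinates, and
\[
\alpha=\rho\,d\theta+H\,dw,\qquad H=\frac{\lambda\rho\theta}{w}+\frac{\rho}{w-1}+\frac{\rho^2}{w+1}.
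\]
The form $d\alpha=d\rho\wedge d\theta+dH\wedge dw$ is nonzero there. Its kernel is the complex line field
\begin{equation}\label{ode}
\frac{d\rho}{dw}=H_\theta=\frac{\lambda\rho}{w},\qquad
\frac{d\theta}{dw}=-H_\rho=-\frac{\lambda\theta}{w}-\frac1{w-1}-\frac{2\rho}{w+1}.
\end{equation}
A complex linear functional vanishes exactly when its real part does. So this line field is also the kernel of $d\re\alpha$, and the abnormal foliation has real rank $2$ over $\{D\neq0\}$.

Since $d\re\alpha$ is a nonzero polynomial form, some derivative of one of its coefficients is a nonzero constant. By \eqref{brackets}, $\Delta$ is bracket-generating.

From now on ``characteristic'' means $\re\alpha$-characteristic. We prove:
\begin{enumerate}
\item[(I)] every point of $\C^3$ is joined to $0$ by a characteristic path;
\item[(II)] $\int_\gamma\alpha$ takes every complex value on characteristic paths $\gamma$ from $0$ to $0$.
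\end{enumerate}
These two statements imply the theorem. Given two points of $\C^3\times\R$, join their projections through $0$ using (I), and insert at $0$ a path from (II) that corrects the $z$-coordinate. The lift is singular by Lemma \ref{singular}.

\subsection{Monodromy}
The system \eqref{ode} is affine in $(\rho,\theta)$. It can be solved along any piecewise smooth curve $w(t)$ in $\C\setminus\{0,\pm1\}$, and $\rho$ stays nonzero. Continue $r$ as a sixteenth root of $\rho\,w^{-4}(w^2-1)^{-4}$. Then $(r,rw,r\theta)$ is a characteristic path in $\C^3$, which we call the \emph{transport} along $w(t)$.

Let $\sigma_0$ and $\sigma_1$ be the positively oriented circles of radius $\frac12$ about $0$ and $1$, based at $w_0=\frac12$. Put $\mu=e^{2\pi i\lambda}=i/2$. The function $\rho$ is a multiple of $w^\lambda$, and two solutions $\theta$ with the same $\rho$ differ by a multiple of $w^{-\lambda}$. So transport along $\sigma_0$ acts by
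\[
\sigma_0:\ (\rho,\theta)\mapsto(\mu\rho,\ \mu^{-1}\theta+h(\rho)),
\]
where $h$ is an affine function. Next, \eqref{ode} gives
\[
\frac{d(\rho\theta)}{dw}=-\frac{\rho}{w-1}-\frac{2\rho^2}{w+1}.
\]
On the disc bounded by $\sigma_1$, the function $\rho=\rho(w_0)(2w)^\lambda$ is holomorphic. By the residue theorem,
\[
\sigma_1:\ (\rho,\theta)\mapsto(\rho,\ \theta+\kappa),\qquad\kappa=-2\pi i\,2^\lambda\ne0.
\]
Let $\sigma_2$ be $\sigma_0$, followed by $\sigma_1$, followed by $\sigma_0^{-1}$. Then
\[
\sigma_2:\ (\rho,\theta)\mapsto(\rho,\ \theta+\mu\kappa).
\]
Thus words in $\sigma_1^{\pm1},\sigma_2^{\pm1}$ fix $\rho$ and translate $\theta$ by arbitrary elements of the lattice $\kappa(\Z+\frac i2\Z)$. Let $K$ be a compact fundamental rectangle of this lattice.

\subsection{Proof of (I)}
If $D=0$ at the given point, the segment to $0$ lies in $\{D=0\}$ and is characteristic. Otherwise, first transport the point to the fibre $w=w_0$.

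From any point of that fibre, proceed as follows. Bring $\theta$ into $K$ by a word in $\sigma_1^{\pm1},\sigma_2^{\pm1}$. Then repeat the following round indefinitely: transport along $\sigma_0$, and bring $\theta$ back into $K$ by a shortest such word.

Each round halves $|\rho|$. Each round starts with $(\rho,\theta)$ in a fixed bounded set, so the words used have bounded length. By \eqref{ode}, $\theta$ and each of its derivatives along the circles are bounded uniformly over all rounds. During the $n$th round, $|r|\le C2^{-n/16}$. The same bound, with constants $C_k$, holds for the $k$th derivative of $r$, since $r^{-1}dr/dw$ is a fixed rational function with poles only at $0,\pm1$. Hence the arcs $(r,rw,r\theta)$ form a tail converging to $0$. This proves (I).

We call the path just constructed, from a point of the fibre $w=w_0$ to $0$, a \emph{descent}.

\subsection{Proof of (II)}
Along any transport, \eqref{ode} gives
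\begin{equation}\label{action}
\alpha=(H-\rho H_\rho)\,dw=-\frac{\rho^2}{w+1}\,dw.
\end{equation}
Since $\re\lambda>0$, the function
\[
F(w)=\int_0^1\frac{t^{2\lambda}\,w}{1+tw}\,dt
\]
is holomorphic on $\C\setminus(-\infty,-1]$. For $|w|<1$ it equals $\sum_{n\ge0}(-1)^nw^{n+1}/(n+1+2\lambda)$, so
\[
F'+\frac{2\lambda}{w}F=\frac1{w+1}.
\]
Therefore $\alpha=-d(\rho^2F)$ along transports that avoid $(-\infty,-1]$. During a descent, $w$ stays on $\sigma_0\cup\sigma_1$ and $\rho\to0$. So a descent starting with $\rho=\rho_0$ satisfies
\begin{equation}\label{descentaction}
\int\alpha=\rho_0^2F(w_0),
\end{equation}
whatever the initial value of $\theta$ and the choice of the root $r$.

Let $\sigma_3$ be a closed curve that runs from $w_0$ to a point near $-1$, goes once positively around a small circle about $-1$, and returns the same way. Transport along $\sigma_3$ brings $\rho$ back to its initial value $\rho_0$. By \eqref{action} and the residue theorem, the integral of $\alpha$ over this transport is
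\[
-2\pi i\,\rho(-1)^2=c\,\rho_0^2,
\]
where $c\ne0$ is a constant.

Now take any $\rho_0\in\C\setminus\{0\}$ and a point with $w=w_0$ and $\rho=\rho_0$. Reach it from $0$ by a reversed descent, transport along $\sigma_3$, and return to $0$ by a descent. By \eqref{descentaction}, the contributions of the two descents cancel. The total integral of $\alpha$ is $c\rho_0^2$, which takes every nonzero complex value. The constant path gives the value $0$. This proves (II) and Theorem \ref{B}. \qed

\end{document}
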